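\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage{amsmath, amssymb, amsthm}

\title{The size of a union of lines in $F^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\P{{\bf P}}
\def\L{{\bf L}}
\def\W{{\bf W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\begin{abstract}
We determine, up to a constant factor, the size of the union of an arbitrary collection of lines in $F^n$ when $F$ is a prime field. It is comparable to the least value of $\sum_j |F|^{\dim V_j}$ over all covers of the collection by varieties $V_j$ of bounded degree. This refines a theorem of R.~Oberlin, in which we also find the asymptotically optimal constant for all finite fields. We obtain sharp bounds under Wolff-type axioms, analogous results for $k$-planes, and a bound conjectured by Guth for the intersection points of curves.
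\end{abstract}
\maketitle

\section{Introduction}

This article concerns the number of points covered by a collection of lines in $F^n$, where $F$ is a finite field. When only the number of lines is known, the best lower bound was found, up to a constant, by R.~Oberlin \cite{Ob}.

\begin{theorem}[Oberlin] \label{oberlin}
Let $d \geq 1$ be an integer and $0 \leq \beta \leq 1$. Every collection $\L$ of at least $|F|^{2(d-1)+\beta}$ lines in $F^n$ satisfies
\[
|\bigcup_{L \in \L} L| \geq c_d |F|^{d+\beta},
\]
where $c_d > 0$ depends only on $d$.
\end{theorem}

The exponent is attained by the lines in about $|F|^\beta$ parallel $d$-planes. The Euclidean counterpart has since been proved by Zahl \cite{Za}, and by Gan \cite{Ga1} for $k$-planes. Over prime fields the sharp exponents are known even when only part of each line is used, by Gan's reduction to the plane \cite{Ga2} and the Szemer\'edi--Trotter theorems of Lewko \cite{Le} and Miao and Xie \cite{MX}. These results describe the worst collection of a given size. Our main result describes every collection.

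A \emph{variety} will be an irreducible closed subset of affine space over an algebraically closed field. We say that a variety $V \subset \overline{F}^n$ contains a line or plane of $F^n$ if it contains its extension to $\overline{F}$. For a collection $\L$ of lines, or of $k$-planes, put
\[
\cH_C(\L) = \min \sum_j |F|^{\dim V_j},
\]
where the minimum is over all families of varieties $V_j$ of degree at most $C$ such that each member of $\L$ lies in some $V_j$.

\begin{theorem} \label{main}
For every $n$ there is a constant $C$ such that, if $F$ is a field of prime order and $\L$ is any collection of lines in $F^n$, then
\begin{equation} \label{maineq}
C^{-1} \cH_C(\L) \leq |\bigcup_{L \in \L} L| \leq C \cH_C(\L).
\end{equation}
\end{theorem}

The upper bound is elementary. The lower bound says that crowding into varieties of bounded degree is the only way for a union of lines to be small. An $m$-dimensional variety of bounded degree contains $\lesssim |F|^{2(m-1)}$ lines, and inserting this in \eqref{maineq} recovers the exponent in Theorem \ref{oberlin}. Our proof uses compactness and gives no explicit value for $C$.

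By a separate and elementary argument, we sharpen Theorem \ref{oberlin} over all finite fields.

\begin{theorem} \label{constant}
For any finite field $F$, Theorem \ref{oberlin} holds with $c_d$ replaced by
\[
\max\Big(\frac16,\ \big(1 - 8|F|^{-1/3}\big)\big(1 - \tfrac12 |F|^{\beta-1}\big)\Big).
\]
\end{theorem}

This is asymptotically optimal. Indeed, take the hyperplanes $y_2 = ay_1 + a^2$ in $F^{d+1}$ for $j$ values of $a$. They contain at least $j|F|^{2(d-1)}$ lines. No three of them meet, so their union has $(1 - \frac{j-1}{2|F|})j|F|^d$ points. Thus, as $|F| \to \infty$, the best constant tends to $1$ if $\beta < 1$ and to $\frac12$ if $\beta = 1$. For comparison, Lund, Saraf and Wolf \cite{LSW} showed that $0.62|F|^3$ lines cover asymptotically at least a proportion $0.38$ of $F^3$. Theorem \ref{constant} gives the optimal proportion, $0.4278$.

We return to Theorem \ref{main}. Unless otherwise stated, implicit constants may depend on $n$ but not on $F$. The first consequence is the Kakeya estimate under the prime-field version of the polynomial Wolff axioms of Guth and Zahl \cite{GZ2}.

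\begin{corollary} \label{pwa}
For every $n$ there is a $C$ with the following property. Let $F$ have prime order, and suppose that each variety $V \subset \overline{F}^n$ of degree at most $C$ contains at most $A|F|^{\dim V - 1}$ lines of $\L$. If $0 < \lambda \leq 1$ and $\P$ contains at least $\lambda |F|$ points of each line of $\L$, then
\[
|\P| \gtrsim A^{-1} \lambda^n |F| |\L|.
\]
\end{corollary}

Lines with distinct directions satisfy the hypothesis with $A \lesssim 1$, so this includes Dvir's theorem \cite{Dv} for prime fields. The closest earlier result is that of Ellenberg and Hablicsek \cite{EH}, which builds on work of Guth and Katz \cite{GK}: over a prime field, $|F|^2$ lines in $F^3$ with at most $|F|$ in any plane cover $\gtrsim |F|^3$ points. For $n = 4$ one must already take account of quadrics \cite{Ta}. In all dimensions there are incidence bounds of Walsh \cite{Wa} and of Tidor, Yu and Zakharov\footnote{The paper \cite{TYZ} also proves a Cayley--Monge--Salmon theorem for flats, and announces a companion paper that we have not seen.} \cite{TYZ}, which measure concentration in varieties of arbitrarily large degree. The point here is that bounded degree suffices.

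Oberlin also considered the \emph{$d$-plane Wolff axiom}, which asks that each $d$-plane contain fewer than $|F|^{2d-3}$ of the lines. Under this axiom he showed that $|F|^\alpha$ lines cover $\gtrsim |F|^{(\alpha+3)/2}$ points when $2d-3 < \alpha < 2d-1$. For prime fields we improve the exponent throughout this range.

\begin{corollary} \label{dplane}
Let $F$ have prime order, $2 \leq d \leq n$, and $2d-3 < \alpha < 2d-1$. If $\L$ satisfies the $d$-plane Wolff axiom and $|\L| \geq |F|^\alpha$, then
\[
|\bigcup_{L \in \L} L| \gtrsim |F|^{\min(\alpha - d + 3,\ d+1)}.
\]
\end{corollary}

The exponent is sharp. For $\alpha \leq 2d-2$, take about $|F|^{2d-3}$ lines in each of about $|F|^{\alpha-2d+3}$ parallel $d$-planes. For larger $\alpha$, take random lines in $F^{d+1}$.

Theorem \ref{main} is false for fields of order $p^2$, because of the Heisenberg example of Mockenhaupt and Tao \cite{MT}. However, if $|F| = p^e$ then a line in $F^n$ is an $e$-plane in $\Fp^{en}$. By Theorem \ref{planes}(a) below, the size of the union is still determined by covers, provided that we use varieties in $\overline{\mathbb{F}}_p^{\,en}$ and let the constants depend on $e$. We use this to prove the following.

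\begin{theorem} \label{nonprime}
Let $|F| = p^e$ with $p$ prime and $e \geq 2$, and let $e'$ be the least prime factor of $e$. If $\L$ is a collection of lines in $F^3$ with at most $|F|$ in any plane, then
\[
|\bigcup_{L \in \L} L| \gtrsim \min\big(|F||\L|,\ |F|^{3 - 1/e'}\big),
\]
where the implicit constant depends only on $e$.
\end{theorem}

Ellenberg and Hablicsek \cite{EH} gave examples with $|\L| = |F|^2$ whose union has about $|F|^{3-1/e'}$ points, and asked whether these are extremal. Theorem \ref{nonprime} shows that they are for each fixed $e$. We do not obtain uniformity in $e$.

The results extend to $k$-planes. Part (b) below sharpens Oberlin's $k$-plane theorem, and part (c) gives, for prime fields, a bound of the kind suggested at the end of his introduction.

\begin{theorem} \label{planes}
Let $\L$ be a collection of $k$-planes in $F^n$, with $k \geq 1$, and let $\P$ be its union.
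\begin{enumerate}[(a)]
\item If $F$ has prime order, then \eqref{maineq} holds, with $C$ depending only on $n$.
\item If $F$ is any finite field, $d \geq k$ is an integer, $0 \leq \beta \leq 1$, and $|\L| \geq |F|^{(k+1)(d-k)+\beta}$, then
\[
|\P| \geq \max\Big(\frac16,\ \big(1 - 8|F|^{-\frac{1}{k+2}}\big)\big(1 - \tfrac12|F|^{\beta-1}\big)\Big) |F|^{d+\beta}.
\]
\item If $F$ has prime order, $k < d \leq n$, and each $d$-plane contains at most $A$ members of $\L$, where $A \geq |F|^{(k+1)(d-k)-k}$, then
\[
|\P| \gtrsim \min\big(A^{-1}|F|^d|\L|,\ |F|^{d+1}\big).
\]
\end{enumerate}
\end{theorem}

Finally, the method behind Theorem \ref{main} applies to curves, and in characteristic zero.

\begin{theorem} \label{rich}
For all $n \geq 2$ and $E \geq 1$ there is a $C$ with the following property. Let $r \geq 1$, and let $K$ be an algebraically closed field of characteristic zero or at least $r$. Let $\W$ be a set of irreducible curves of degree at most $E$ in $K^n$. If each variety $V$ of degree at most $C$, including $K^n$, contains at most $r^{\dim V - 1}$ of the curves, then at most $Cr|\W|$ points lie on two or more of them.
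\end{theorem}

With $r = |\W|^{1/(n-1)}$ this is the bound conjectured by Guth \cite[Conjecture 2.5]{Gu}. The case $n=3$ is due to Guth and Zahl \cite{GZ1}.

Section \ref{prsection} develops a decomposition of hypersurfaces that underlies most of our results. In Section \ref{linesection} we deduce Theorems \ref{main}, \ref{nonprime} and \ref{rich}, Corollary \ref{pwa}, and Theorem \ref{planes}(a). In Section \ref{planesection} we prove parts (b) and (c) of Theorem \ref{planes}, whose cases $k=1$ give Theorem \ref{constant} and Corollary \ref{dplane}.

\section{Preliminaries} \label{prsection}

Here is a sketch of the argument. As in \cite{Dv}, a small union of lines lies in a hypersurface whose degree $D$ is a small multiple of $|F|$. We cut this hypersurface into disjoint pieces, each lying in a hypersurface of \emph{bounded} degree, so that every line stays in a single piece apart from $O(D)$ of its points. Each piece can then be projected to a space of lower dimension and handled by induction.

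Throughout, $K$ is an algebraically closed field, $y = (y_1, \ldots, y_n)$ are the coordinates on $K^n$, $\partial_j = \partial/\partial y_j$, and $Z(f)$ is the zero set of $f$. We use the following standard facts about a variety $V \subset K^n$ of dimension $k$.
\begin{enumerate}[(V1)]
\item (B\'ezout) If $h$ does not vanish identically on $V$, the components of $V \cap Z(h)$ have dimension $k-1$ and total degree at most $\deg V \deg h$. By slicing with coordinate hyperplanes, $|V \cap F^n| \leq \deg V\, |F|^k$ for each finite subfield $F$.
\item $V$ is the common zero set of polynomials of degree at most $\deg V$. The closure of a linear image of $V$ has degree at most $\deg V$.
\item Some $k$ of the coordinates, say $y_1, \ldots, y_k$, form a separating transcendence basis of $K(V)$ over $K$. For each $l > k$ there is then a polynomial $u_l(y_1, \ldots, y_k, y_l)$ of degree at most $\deg V$ that vanishes on $V$, while $\partial_l u_l$ does not vanish identically on $V$.
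\end{enumerate}

The pieces will be level sets of rational functions that are constant along lines, and our first lemma supplies these functions. One should think of $x$ as a generic point of an $m$-dimensional variety of enormous degree, and of $\delta$ as differentiation along a curve of bounded degree. The idea that high-order vanishing at a generic point propagates along chains of curves comes from the work of Nadel \cite{Na}, Campana \cite{Ca}, and Koll\'ar, Miyaoka and Mori \cite{KMM} on Fano manifolds.

\begin{lemma} \label{difflemma}
Let $\Lambda$ be a field of characteristic zero with commuting derivations $\xi_1, \ldots, \xi_m$, and let $x \in \Lambda^n$ with $m < n$. Call a derivation $\delta$ of an extension field $\Omega \supset \Lambda$ \emph{admissible} if
\begin{enumerate}[(a)]
\item $\delta|_\Lambda$ is an $\Omega$-linear combination of $\xi_1, \ldots, \xi_m$;
\item the entries of $x$ generate a field of transcendence degree at most one over $\ker \delta$.
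\end{enumerate}
Then there is a nonzero $g \in \Lambda[y]$ with $g(x) = 0$ whose coefficients are annihilated by every admissible derivation of every extension.
\end{lemma}

\begin{proof}
Assume first that $\Lambda$ is algebraically closed. For an integer $N \geq 1$, let $\nu = (x^\alpha)_{|\alpha| \leq N}$, and identify polynomials of degree at most $N$ with their coefficient vectors. Derivations act on vectors entrywise, and hence on polynomials through their coefficients. Let
\[
A(N,M) = \{g \in \Lambda[y] : \deg g \leq N,\ g \cdot \xi^\gamma \nu = 0 \text{ for all } |\gamma| \leq M\},
\]
where $\xi^\gamma = \xi_1^{\gamma_1} \cdots \xi_m^{\gamma_m}$. Call a prime ideal $\fq \subset \Lambda[y]$ \emph{large} if there is an integer $B \geq 0$ with $A(N,BN) \subset \fq$ for all $N$. A large ideal is nonzero, since $\binom{N+n}{n} > (BN+1)^m$ once $N$ is big enough. The ideal of polynomials vanishing at $x$ is large, with $B = 0$. Chains of primes in $\Lambda[y]$ are finite, so it contains a minimal large prime $\fq$. Fix $B$ for this $\fq$.

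Let $\delta$ be an admissible derivation of $\Omega$, and set
\[
\fq' = \{g \in \Lambda[y] : \delta^j g \in \fq\Omega[y] \text{ for all } j \geq 0\}.
\]
Then $\fq' \subset \fq\Omega[y] \cap \Lambda[y] = \fq$. Since $\Lambda$ is algebraically closed, $\Omega[y]/\fq\Omega[y]$ is a domain. The map $g \mapsto \sum_j (\delta^j g) t^j/j!$ is a ring homomorphism from $\Lambda[y]$ to the power series ring over this domain, and its kernel is $\fq'$. So $\fq'$ is prime. We will show that it is large.

Fix $N$, and let $J_M$ be the $\Omega$-span of the vectors $\xi^\gamma\nu$ with $|\gamma| \leq M$. Let $\mathcal{T}$ be the set of derivations of $\Omega$ that satisfy (a). It contains $\delta$ and, as the characteristic is zero, an extension of each $\xi_i$. By the Leibniz rule,
\begin{equation} \label{raise}
w J_M \subset J_{M+1} \qquad (w \in \mathcal{T}).
\end{equation}
Also $\mathcal{T}$ is closed under commutators. Indeed, if $w$ and $w'$ restrict to $\sum b_i\xi_i$ and $\sum b_i'\xi_i$, then $[w,w']$ restricts to $\sum (wb_i' - w'b_i)\xi_i$.

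By (b), the entries of $\nu$ span a space of dimension at most $B'N$ over $\ker\delta$, for some integer $B'$ independent of $N$. So $\nu$ is an $\Omega$-linear combination of at most $B'N$ vectors annihilated by $\delta$, and the vectors $\nu, \delta\nu, \delta^2\nu, \ldots$ span an $\Omega$-space of dimension at most $B'N$. Once one of them lies in the span of its predecessors, so do all later ones. The first $B'N$ of them therefore span this space, and \eqref{raise} gives the case $\gamma = 0$ of
\begin{equation} \label{jets}
\delta^j \xi^\gamma \nu \in J_{|\gamma| + B'N} \qquad \text{for all } j \geq 0.
\end{equation}
The general case follows by induction on $|\gamma|$. If $w \in \mathcal{T}$ extends $\xi_i$, then
\[
\delta^j w = \sum_{l=0}^j \binom{j}{l} w_l\, \delta^{j-l}, \qquad \text{where } w_0 = w,\ w_{l+1} = [\delta, w_l],
\]
and \eqref{raise} applies to each $w_l$.

Let $J'$ be the $\Omega$-span of all $\delta^j\xi^\gamma\nu$ with $j \geq 0$ and $|\gamma| \leq BN$. It is stable under $\delta$, and hence so is its orthogonal complement. By \eqref{jets}, $J_{BN} \subset J' \subset J_{(B+B')N}$. Thus, if $g \in A(N,(B+B')N)$, every $\delta^j g$ is orthogonal to $J_{BN}$. This means that $\delta^j g$ lies in the $\Omega$-span of $A(N,BN) \subset \fq$. So $\fq'$ is large, and by minimality $\fq' = \fq$.

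Now choose a nonzero $g \in \fq$ with as few monomials as possible, and scale it so that one coefficient is $1$. For each admissible $\delta$, the polynomial $\delta g$ lies in $\fq\Omega[y]$ and has fewer monomials than $g$. Its components with respect to a $\Lambda$-basis of $\Omega$ lie in $\fq$ and also have fewer monomials, so they vanish. Hence $\delta g = 0$.

For general $\Lambda$, recall that derivations in characteristic zero extend uniquely to algebraic extensions. Apply the previous case to $\overline{\Lambda}$ to obtain $g \in \overline{\Lambda}[y]$. An admissible derivation of $\Omega$ extends to $\overline{\Omega}$, and the extension is admissible for every $\Lambda$-embedding $\overline{\Lambda} \to \overline{\Omega}$. It therefore annihilates all conjugates of $g$ over $\Lambda$. Their product is the required polynomial.
\end{proof}

To pass from vanishing derivatives to constancy, we need the characteristic to be large.

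\begin{lemma} \label{constlemma}
Let $W \subset K^n$ be a variety, and let $a,b$ be polynomials of degree at most $D$, with $b$ not identically zero on $W$. Suppose that $K$ has characteristic zero or greater than $D \deg W$. If every $K$-derivation of $K(W)$ annihilates $a/b$, then $a/b$ is constant on $W$.
\end{lemma}

\begin{proof}
In characteristic zero, $a/b$ is algebraic over $K$ and so belongs to $K$. In characteristic $p$, it is a $p$-th power in $K(W)$. Its divisor of poles, on the normalization of the projective closure of $W$, is then $p$ times an effective divisor. That divisor of poles has degree at most $D\deg W < p$, so it is zero and $a/b$ is constant.
\end{proof}

We can now construct the decomposition.

\begin{proposition} \label{decomp}
For all $n,E \geq 1$ there is a $C_0 \geq 1$ with the following property. Let $D \geq 1$, let $K$ have characteristic zero or greater than $C_0D$, and let $f \in K[y]$ be nonzero of degree at most $D$. Then one can assign to each $x \in Z(f)$ a nonzero polynomial $g_x$ so that
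\begin{enumerate}[(a)]
\item $\deg g_x \leq C_0$ and $g_x(x) = 0$;
\item for each variety $W \subset Z(f)$ of degree at most $E$ there is a polynomial $h_W$ of degree at most $C_0D$, not identically zero on $W$, such that $g_x$ is the same polynomial $g_W$ for all $x \in W \setminus Z(h_W)$.
\end{enumerate}
In particular $W \subset Z(g_W)$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1, (removing singular points):}\\
Write $Z^*(f)$ for the set where $f = 0$ and $\nabla f \neq 0$. It suffices to prove the \emph{restricted statement}, in which $g_x$ is defined only for $x \in Z^*(f)$, only those $W \subset Z(f)$ that meet $Z^*(f)$ are considered, and $W \setminus Z(h_W) \subset Z^*(f)$.

To see this, list the multi-indices $\alpha$ so that $|\alpha|$ is nondecreasing. For each $\alpha \neq 0$, choose a derivative $f_\alpha$ of $f$ of order $|\alpha|-1$ with $\partial_j f_\alpha = \partial^\alpha f$ for some $j$. For $x \in Z(f)$, let $\alpha(x)$ be the first index with $\partial^\alpha f(x) \neq 0$. It exists by Taylor's formula and our assumption on the characteristic. Then $x \in Z^*(f_{\alpha(x)})$, and we take $g_x$ from the restricted statement for $f_{\alpha(x)}$. Given $W$, let $\alpha$ be the first index for which $\partial^\alpha f$ is not identically zero on $W$. Then $W \subset Z(f_\alpha)$, and $\alpha(x) = \alpha$ on $W \setminus Z(\partial^\alpha f)$. So we need only multiply the polynomial $h_W$ obtained for $f_\alpha$ by $\partial^\alpha f$, and increase $C_0$ by one.

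\medskip
\noindent{\bf Step 2, (compactness):}\\
Suppose that the restricted statement is false. For each positive integer $i$, choose a counterexample $K_i, D_i, f_i$ with $C_0 = i$. Let $I$ be the set of pairs $(i,W)$, where $W \subset Z(f_i)$ is a variety of degree at most $E$ that meets $Z^*(f_i)$. We allow $W$ to be a point.

Let $R$ be the ring of sequences $a = (a_i)$ with $a_i \in K_i[y]$ and $\deg a_i = O(D_i)$. It contains $f = (f_i)$ and is closed under each $\partial_j$. Let $\cB$ be the Boolean algebra of subsets of $I$ generated by the sets
\[
I_a = \{(i,W) : a_i \text{ vanishes on } W\}, \qquad a \in R.
\]
Taking $a$ to be a sequence of zeros and ones shows that $\cB$ contains the \emph{tails} $\{(i,W) : i \geq i_0\}$.

A \emph{rule} consists of finitely many elements $a_\alpha \in R$, indexed by multi-indices, one of which is designated as the denominator $b$. The rule is \emph{valid} at $(i,W)$ if $b_i$ is not identically zero on $W$, each $a_{\alpha,i}/b_i$ is constant on $W$, and $\sum_\alpha a_{\alpha,i}(y)y^\alpha$ vanishes on $W$. Call $S \in \cB$ \emph{good} if some rule is valid at every element of $S$. In Step 3 we will prove that
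\begin{equation} \label{claim}
\text{every ultrafilter on $I$ containing the tails contains a good set.}
\end{equation}

Granting this, finitely many good sets $S_1, \ldots, S_t$ cover some tail. Otherwise the tails and the complements of the good sets would have the finite intersection property, and would lie in an ultrafilter. Fix a rule for each $S_j$. Choose a finite set $R_0 \subset R$ that contains $\partial_1 f, \ldots, \partial_n f$ and the denominators of these rules, and such that each $S_j$ is a Boolean combination of sets $I_a$ with $a \in R_0$.

Let $i$ be large. For $x \in Z^*(f_i)$, take the rule of the first $S_j$ containing $(i,\{x\})$, and put
\[
g_x(y) = \sum_\alpha \frac{a_{\alpha,i}(x)}{b_i(x)}\, y^\alpha .
\]
This polynomial is nonzero and vanishes at $x$. For $(i,W) \in I$, let $h_W$ be the product of those $a_i$, with $a \in R_0$, that are not identically zero on $W$. If $x \in W \setminus Z(h_W)$, then $x \in Z^*(f_i)$, and $(i,\{x\})$ lies in the same sets $S_j$ as $(i,W)$. Validity at $(i,W)$ now shows that $g_x$ does not depend on $x$. Since $\deg g_x = O(1)$ and $\deg h_W = O(D_i)$ uniformly in $i$, this contradicts the choice of the $i$-th counterexample for large $i$.

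\medskip
\noindent{\bf Step 3, (proof of \eqref{claim}):}\\
Let $\cU$ be an ultrafilter containing the tails, and let $\cV$ be any ultrafilter on $I$ containing $\cU \cap \cB$. The ultraproduct $\Omega_\cV$ of the function fields $K_i(W)$ along $\cV$ is a field of characteristic zero. Restriction of polynomials gives a homomorphism $R \to \Omega_\cV$. Its kernel is $\fp = \{a : I_a \in \cU\}$, which does not depend on $\cV$. So the fraction field $\Lambda$ of $R/\fp$ embeds in every $\Omega_\cV$. Write $\bar a$ for the image of $a$ in $\Lambda$, and put $x_j = \bar y_j$.

Let $T$ be the space of derivations $\xi$ of $\Lambda$ that obey the chain rule
\begin{equation} \label{chain}
\xi \bar a = \sum_{j=1}^n (\xi x_j)\, \overline{\partial_j a} \qquad (a \in R).
\end{equation}
The map $\xi \mapsto (\xi x_j)_j$ identifies $T$ with the space of solutions $v \in \Lambda^n$ of
\begin{equation} \label{system}
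\sum_{j=1}^n v_j\, \overline{\partial_j a} = 0 \qquad (a \in \fp),
\end{equation}
since each solution defines a derivation through \eqref{chain}. We have $f \in \fp$, and $\overline{\partial_j f} \neq 0$ for some $j$ by the definition of $I$. So $m = \dim T < n$. Applying \eqref{chain} twice and using the symmetry of second derivatives, we see that $T$ is closed under commutators. Choose a basis $\xi_1, \ldots, \xi_m$ of $T$ that is dual to some $m$ of the $x_j$. The commutators of the $\xi_l$ lie in $T$ and annihilate those $x_j$, so they vanish.

Let $g \in \Lambda[y]$ be given by Lemma \ref{difflemma}. After dividing by one of its coefficients, we can write $g = \sum_\alpha (\bar a_\alpha/\bar b)y^\alpha$ for some rule with $\bar b \neq 0$. Let $G \subset I$ be the set on which this rule is valid. We claim that $G \in \cV$ for every $\cV$ as above.

For $\cV$-almost all $(i,W)$, the dimension $k$ of $W$ and the coordinates chosen in (V3) are the same, say $y_1, \ldots, y_k$. The $K_i$-derivations of $K_i(W)$ have a basis dual to these coordinates, and these bases induce derivations $\delta_1, \ldots, \delta_k$ of $\Omega_\cV$. Each $\delta_l$ obeys \eqref{chain}. So $(\delta_l x_j)_j$ solves \eqref{system} over $\Omega_\cV$, and is a linear combination of solutions over $\Lambda$. This is condition (a) of Lemma \ref{difflemma}.

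Next, $\ker\delta_l$ contains the ultraproduct $K^*$ of the fields $K_i$, and all of $x_1, \ldots, x_k$ except $x_l$. The polynomials in (V3) have degree at most $E$, so they define polynomials over $K^*$, which show that every $x_j$ is algebraic over $K^*(x_1, \ldots, x_k)$. This gives condition (b).

Hence each $\delta_l$ annihilates each $\bar a_\alpha/\bar b$. Since the degrees of $a_{\alpha,i}$ and $b_i$ are $O(D_i)$, while $K_i$ has characteristic zero or greater than $iD_i$, Lemma \ref{constlemma} shows that $a_{\alpha,i}/b_i$ is constant on $W$ for $\cV$-almost all $(i,W)$. Together with $g(x) = 0$, this gives $G \in \cV$.

It follows that $G$ contains a member of $\cU \cap \cB$, since otherwise some ultrafilter would contain both $\cU \cap \cB$ and $I \setminus G$. That member is good.
\end{proof}

\section{Unions of lines} \label{linesection}

Say that a set $\P \subset K^n$ is \emph{$r$-dense} in a variety $W$ if every polynomial of degree less than $r$ that vanishes on $\P \cap W$ vanishes on $W$. Theorem \ref{main} is a special case of the next statement.

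\begin{proposition} \label{cover}
For all $n$ and $E$ there is a $C$ with the following property. Let $r > 0$, and let $K$ have characteristic zero or at least $r$. Let $\W$ be a finite collection of varieties of degree at most $E$ in $K^n$, and let $\P$ be a finite set that is $r$-dense in each of them. Then there are varieties $V_j$ of degree at most $C$ such that each member of $\W$ lies in some $V_j$ and
\[
\sum_j r^{\dim V_j} \leq C|\P|.
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{planes}(a) assuming Proposition \ref{cover}]
The upper bound in \eqref{maineq} follows from (V1). No nonzero polynomial of degree less than $|F|$ vanishes on $F^k$. So the lower bound is the proposition with $K = \overline{F}$, $E = 1$ and $r = |F|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pwa} assuming Proposition \ref{cover}]
Take $r = \lambda|F|$. The resulting cover satisfies
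\[
|\L| \leq A\sum_j |F|^{\dim V_j - 1} \leq A|F|^{-1}\lambda^{-n}\sum_j r^{\dim V_j} \lesssim A|F|^{-1}\lambda^{-n}|\P|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
We argue by induction on $n$, the case $n=0$ being trivial. Implicit constants depend on $n$ and $E$. We may assume that $\W$, and hence $\P$, is nonempty. Let $D = \lfloor r/(2C_0) \rfloor$, with $C_0$ from Proposition \ref{decomp}.

\medskip
\noindent{\bf Case 1, $\big(|\P| \geq \binom{D+n}{n}\big)$:}\\
Here $|\P| \geq (D+1)^n/n! \gtrsim r^n$, so the single variety $K^n$ will do.

\medskip
\noindent{\bf Case 2, $\big(|\P| < \binom{D+n}{n}\big)$:}\\
Now $D \geq 1$, and some nonzero $f$ of degree at most $D$ vanishes on $\P$. By density it vanishes on every $W \in \W$. Apply Proposition \ref{decomp}, and for each $g$ that occurs as some $g_W$ put
\[
\W_g = \{W \in \W : g_W = g\}, \qquad \P_g = \{x \in \P : g_x = g\}.
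\]
The sets $\P_g$ are disjoint. Moreover $\P_g$ is $(r/2)$-dense in each $W \in \W_g$. Indeed, if $u$ has degree less than $r/2$ and vanishes on $\P_g \cap W$, then $uh_W$ has degree less than $r$ and vanishes on $\P \cap W$. So $uh_W$ vanishes on $W$, and by irreducibility so does $u$.

Fix $g$, and choose a linear surjection $\pi : K^n \to K^{n-1}$ whose kernel is not in the zero set of the top-degree part of $g$. Then $\pi$ restricts to a finite map on $Z(g)$. The images $\pi(W)$, for $W \in \W_g$, are varieties of degree at most $E$ in which $\pi(\P_g)$ is $(r/2)$-dense. By induction they are covered by varieties $V'_j$ of bounded degree with
\[
\sum_j (r/2)^{\dim V_j'} \lesssim |\P_g|.
\]
By (V1), $\pi^{-1}(V_j') \cap Z(g)$ has boundedly many components, each of bounded degree and of dimension $\dim V_j'$. As $j$ varies these components cover $\W_g$, and they contribute $\lesssim |\P_g|$ to the required sum. Summing over $g$ completes the proof.
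\end{proof}

The same induction counts intersection points.

\begin{proof}[Proof of Theorem \ref{rich}]
We show that there is a $C_n$, depending only on $n$ and $E$, for which the following holds. If each variety $V$ of degree at most $C_n$ contains at most $Ar^{\dim V - 1}$ of the curves, then there are $\lesssim r|\W|$ intersection points. Here implicit constants depend on $n$, $E$ and $A$.

If $n = 2$ or $r \lesssim 1$, then $|\W| \lesssim r$, and the claim holds because two curves meet in at most $E^2$ points. Otherwise let $D = \lfloor r/(2C_0) \rfloor$. Vanishing on a curve imposes at most $ED+1$ linear conditions on a polynomial of degree at most $D$. Since $|\W| \leq Ar^{n-1}$, we can split $\W$ into $O(1)$ parts, any two of which lie together in a hypersurface of degree at most $D$. Treating each pair of parts separately, we may assume that all the curves lie in such a hypersurface.

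Apply Proposition \ref{decomp}, and define $\W_g$ as before. The sets $W \cap Z(h_W)$ contain $\lesssim r|\W|$ points in all. Every other intersection point lies on two curves from the same class $\W_g$. For each $g$, choose $\pi$ as in the previous proof. Since $n \geq 3$, a generic choice keeps the curves of $\W_g$ distinct, and also their intersection points. Put $C_n = C_0C_{n-1}$. If $V' \subset K^{n-1}$ has degree at most $C_{n-1}$, then $\pi^{-1}(V') \cap Z(g)$ has total degree at most $C_n$, so $V'$ contains at most $C_nAr^{\dim V' - 1}$ of the projected curves. By induction, $\W_g$ has $\lesssim r|\W_g|$ intersection points. Now sum over $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonprime}]
Let $q = p^e$ and $K = \overline{F}$. Define $\iota : F^3 \to (K^3)^e$ by $\iota(x) = (x, x^p, \ldots, x^{p^{e-1}})$, with powers taken coordinatewise, and index the $e$ blocks of coordinates by $\mathbb{Z}/e$. This map is $\Fp$-linear and takes an $\Fp$-basis to a $K$-basis. For a line $L$, the affine span $\tilde L$ of $\iota(L)$ is a product of $e$ lines, one in each block, and $\iota(L)$ is $p$-dense in $\tilde L$.

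Apply Proposition \ref{cover} to the planes $\tilde L$ with $r = p$. If some $V_j$ has dimension at least $3e - e/e'$, the union has $\gtrsim q^{3-1/e'}$ points. So it suffices to show that a variety $V$ with $\dim V < 3e - e/e'$ satisfies
\begin{equation} \label{fewlines}
|\{L \in \L : \tilde L \subset V\}| \lesssim p^{\dim V}/q.
\end{equation}
Here, and in the word ``bounded'', we allow dependence on $e$ and $\deg V$. We may assume that $p$ is large.

We prove \eqref{fewlines} by induction on $\dim V$; it is trivial when $\dim V < e$. Let $h$ be a polynomial of bounded degree that is not identically zero on $V$. The inductive hypothesis accounts for the planes $\tilde L \subset V \cap Z(h)$, and for any other $\tilde L \subset V$ only $O(q/p)$ points of $\iota(L)$ lie in $Z(h)$. We may therefore \emph{discard} boundedly many such sets $Z(h)$, and each remaining line keeps at least $q/2$ points. Since $|\iota^{-1}(V)| \lesssim p^{\dim V}$ by (V1), we are done whenever each remaining point lies on at most two remaining lines.

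Each $\tilde L$ is preserved by $\sigma(z_0, \ldots, z_{e-1}) = (z_{e-1}^p, z_0^p, \ldots, z_{e-2}^p)$. If $\sigma V \neq V$, the planes in \eqref{fewlines} all lie in $V \cap \sigma V$ and can be discarded. So assume $\sigma V = V$. Let $T \subset K(V)^{3e}$ be the space of rational vector fields tangent to $V$, and let $H_j \subset T$ consist of those supported in block $j$. By invariance the $H_j$ have the same dimension, which is at most two because $\dim V < 3e$. Write $\nabla_j$ for the gradient in block $j$. Then $H_j$ is the common annihilator of the vectors $\nabla_j u$, as $u$ runs over the polynomials in (V3).

If $x \in L$ and $\tilde L \subset V$, the direction $v$ of $L$ is orthogonal to each $\nabla_0 u(\iota x)$. When $\dim H_0 \leq 1$, this determines $L$ from $x$ once we discard the zero set of a $2 \times 2$ minor, and we are done. So let $\dim H_0 = 2$. Fix $u$ with $\nabla_0 u \neq 0$ in $K(V)^3$. Let $\omega$ be $\nabla_0 u$ divided by one of its nonzero entries, and discard the zero set of that entry. Thus $H_0 = \omega^\perp$.

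Join $i \neq j$ by an edge if $T$ contains a field that is supported in blocks $i$ and $j$ but does not lie in $H_i + H_j$. The two blocks of such a field are nonzero modulo $H_i$ and $H_j$ respectively. So fields attached to the edges of a forest are linearly independent modulo $\bigoplus H_j$. The graph is invariant under translation of $\mathbb{Z}/e$. If it had an edge, it would have at most $e/e'$ components, and a spanning forest would give $\dim V \geq 2e + (e - e/e')$. Hence there are no edges.

Let $\xi \in H_0$ and $\eta \in H_j$ with $j \neq 0$. The commutator $[\eta,\xi] \in T$ is supported in blocks $0$ and $j$, so its block $0$, which is $\eta(\xi)$, lies in $H_0$. Differentiating $\omega \cdot \xi = 0$ gives $\eta(\omega) \cdot \xi = 0$. Thus $\eta(\omega)$ is a multiple of $\omega$. As one entry of $\omega$ is $1$, we conclude that
\begin{equation} \label{flat}
\eta(\omega) = 0.
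\end{equation}

Now consider the Hessian $Q$ of $u$ in block $0$. Suppose that its restriction to $H_0$ is nonzero. After discarding a hypersurface, its restriction to $\omega^\perp$ is nonzero at each remaining point. The equations $\omega \cdot v = Q(v,v) = 0$ then allow at most two directions $v$, and we are done.

Otherwise $\eta(\omega) \cdot \xi = 0$ for all $\xi,\eta \in H_0$, so \eqref{flat} holds for $j = 0$ as well. For each $j$ choose $u^{(j)}$ from (V3) with $\nabla_j u^{(j)} \neq 0$, and discard the zero set of a nonzero entry of this vector. By \eqref{flat}, the block $j$ gradient of each entry of $\omega$ is proportional on $V$ to $\nabla_j u^{(j)}$. It therefore annihilates the direction of the $j$-th factor of each remaining $\tilde L$. By Lemma \ref{constlemma}, $\omega$ is constant on $\tilde L$.

Attach to each remaining point $x$ the plane $x + \omega(\iota x)^\perp \subset K^3$. All remaining points of a remaining line $L$ receive the same plane, and this plane contains $L$. Group the lines according to their planes. Different groups have disjoint sets of remaining points. By hypothesis a group has $s \leq q$ lines, and by Cauchy--Schwarz it has at least $(sq/2)^2/(sq + s^2) \geq sq/8$ remaining points. Summing over the groups gives \eqref{fewlines}.
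\end{proof}

\section{Unions of planes} \label{planesection}

Write $q = |F|$. A $k$-plane has $q^{k(k+1)}\prod_{j=1}^k(1-q^{-j}) \geq \frac14 q^{k(k+1)}$ ordered affine bases. Hence, for every $S \subset F^n$,
\begin{equation} \label{bases}
|\{k\text{-planes contained in } S\}| \leq 4\big(q^{-k}|S|\big)^{k+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{planes}(c)]
We may assume that $q$ is large. Take a cover from part (a). If some $V_j$ has dimension greater than $d$, then $|\P| \gtrsim q^{d+1}$. So it suffices to show that a variety $V$ of bounded degree and dimension $m \leq d$ contains $\lesssim Aq^{m-d}$ members of $\L$. By \eqref{bases} and (V1) it contains $\lesssim q^{(k+1)(m-k)}$ of them, which is enough when $m < d$. If $m = d$ and $V$ is an affine subspace, then $V \cap F^n$ lies in a $d$-plane and we use the hypothesis.

In the remaining case there are $x^*, y^* \in V$ and $t \in \overline{F}$ with $(1-t)x^* + ty^* \notin V$. By (V2), there is a polynomial $u$ of bounded degree that vanishes on $V$ but not at this point. Put
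\[
H(x,y) = u((1-t)x + ty), \qquad h(x) = H(x,y^*).
\]
The $k$-planes in $V \cap Z(h)$ are accounted for by the case $m < d$. Any other $k$-plane in $V$ has $\gtrsim q^{k(k+1)}$ affine bases $(x_0, \ldots, x_k)$ with $h(x_0) \neq 0$, and these satisfy $H(x_0,x_j) = 0$ for each $j$. Since $H(x_0,\cdot)$ is not identically zero on $V$, there are $\lesssim q^{d + k(d-1)}$ such tuples in all. The number of these $k$-planes is therefore
\[
\lesssim q^{d + k(d-1) - k(k+1)} = q^{(k+1)(d-k)-k} \leq A. \qedhere
\]
\end{proof}

For part (b) we apply the second moment method to a random slice, chosen so that few planes survive and inclusion-exclusion is efficient.

\begin{proof}[Proof of Theorem \ref{planes}(b)]
Put $s = q^\beta$ and $\mu = q^{-d}|\P|$. Let $S$ be the common zero set of $d-k$ independent, uniformly random affine functions $F^n \to F$, and set
\[
M = |\{L \in \L : L \subset S\}|, \qquad X = q^{-k}|\P \cap S|.
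\]
Affinely independent points belong to $S$ independently, each with probability $q^{-(d-k)}$. In particular, a $k$-plane $L$ lies in $S$ with probability $q^{-(k+1)(d-k)}$, independently of any one point outside $L$. Consequently
\begin{equation} \label{moments}
\begin{gathered}
\EE M \geq s, \qquad \EE X = \mu, \qquad \EE(X-\mu)^2 \leq \mu q^{-k},\\
\EE[M(X-1)] \leq \mu\,\EE M.
\end{gathered}
\end{equation}
Two distinct $k$-planes share at most $q^{k-1}$ points, so
\begin{equation} \label{incexc}
X \geq j - \frac{j(j-1)}{2q} \qquad \text{for every integer } 0 \leq j \leq M.
\end{equation}

If $M \geq 1$, then \eqref{incexc} with $j = \min(M,q)$ gives $X - 1 \geq (j-1)/2$. So $M \leq 2X$ when $M \leq q$, and $X - 1 \geq q/4$ when $M > q$. In all cases $M \leq 2X + 4M(X-1)/q$. Taking expectations and dividing by $\EE M$, we get
\[
1 \leq \frac{2\mu}{s} + \frac{4\mu}{q} \leq \frac{6\mu}{s},
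\]
which is the first bound.

For the second, let $\epsilon = 4q^{-1/(k+2)}$; we may assume $\epsilon < \frac12$. The function $\phi(t) = t - t^2/(2q)$ is increasing on $[0,q]$. Put $t = (1-\epsilon)s$ and $Y = 4s/\epsilon$, and suppose for a contradiction that $\mu \leq (1-\epsilon)\phi(t)$. In particular $\mu \leq s$. We bound $M$ in three ranges.
\begin{enumerate}[(i)]
\item If $X < \phi(t)$, then $M < t$, by \eqref{incexc} with $j = \lceil t \rceil$.
\item If $\phi(t) \leq X \leq Y$, then $\epsilon X \leq X - \mu$, and \eqref{bases} gives
\[
M \leq 4X^{k+1} \leq 4Y^{k-1}\epsilon^{-2}(X-\mu)^2.
\]
\item If $X > Y$, then $M \leq MX/Y$.
\end{enumerate}
Adding these bounds and using \eqref{moments}, together with $1 \leq s \leq q$, we obtain
\begin{align*}
\EE M &\leq t + 4Y^{k-1}\epsilon^{-2}sq^{-k} + \frac{2s}{Y}\,\EE M \\
&\leq (1-\epsilon)s + \frac{\epsilon s}{16} + \frac{\epsilon}{2}\,\EE M.
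\end{align*}
This contradicts $\EE M \geq s$. Therefore
\[
\mu > (1-\epsilon)\phi(t) \geq (1-\epsilon)^2\phi(s) \geq (1-2\epsilon)\Big(1 - \frac{s}{2q}\Big)s,
\]
which is the second bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ca} F.~Campana, \emph{Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel}, Bull. Soc. Math. France \textbf{119} (1991), 479--493.

\bibitem{Dv} Z.~Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009), 1093--1097.

\bibitem{EH} J.~S. Ellenberg and M.~Hablicsek, \emph{An incidence conjecture of Bourgain over fields of positive characteristic}, arXiv:1311.1479.

\bibitem{Ga1} S.~Gan, \emph{Hausdorff dimension of unions of $k$-planes}, arXiv:2305.14544.

\bibitem{Ga2} S.~Gan, \emph{Furstenberg set problem and exceptional set estimate in prime fields: dimension two implies higher dimensions}, arXiv:2409.11637.

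\bibitem{Gu} L.~Guth, \emph{Ruled surface theory and incidence geometry}, arXiv:1606.07682.

\bibitem{GK} L.~Guth and N.~H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. \textbf{225} (2010), 2828--2839.

\bibitem{GZ1} L.~Guth and J.~Zahl, \emph{Algebraic curves, rich points, and doubly-ruled surfaces}, Amer. J. Math. \textbf{140} (2018), 1187--1229.

\bibitem{GZ2} L.~Guth and J.~Zahl, \emph{Polynomial Wolff axioms and Kakeya-type estimates in $\mathbb{R}^4$}, Proc. London Math. Soc. \textbf{117} (2018), 192--220.

\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem{Le} M.~Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{LSW} B.~Lund, S.~Saraf, and C.~Wolf, \emph{Finite field Kakeya and Nikodym sets in three dimensions}, arXiv:1609.01048.

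\bibitem{MX} C.~Miao and R.~Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{MT} G.~Mockenhaupt and T.~Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. \textbf{121} (2004), 35--74.

\bibitem{Na} A.~M. Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

\bibitem{Ob} R.~Oberlin, \emph{Unions of lines in $F^n$}, Mathematika \textbf{62} (2016), 738--752.

\bibitem{Ta} T.~Tao, \emph{A new bound for finite field Besicovitch sets in four dimensions}, arXiv:math/0204251.

\bibitem{TYZ} J.~Tidor, H.-H.~H. Yu, and D.~Zakharov, \emph{The Erd\H{o}s distinct distances problem in $\mathbb{R}^3$}, arXiv:2608.14454.

\bibitem{Wa} M.~N. Walsh, \emph{Concentration estimates for algebraic intersections}, arXiv:1906.05843.

\bibitem{Za} J.~Zahl, \emph{Unions of lines in $\mathbb{R}^n$}, arXiv:2208.02913.

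\end{thebibliography}
\end{document}
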